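# On the Markov sequence problem for the Jacobi polynomials of a root system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a positive product formula for the Heckman–Opdam Jacobi polynomials of every reduced irreducible root system, for all sufficiently small constant multiplicities. This solves the Markov sequence problem for these polynomials. The proof writes the triple product kernel as an integral. The sign of the integrand is found from a maximum principle in the Kazhdan–Lusztig basis and a count of stable parabolic bundles on the projective line.

Mathematics Subject Classification Numbers: 33C52, 43A62, 20C08, 14H60

## 1 Introduction

### 1.1 The theorems of Bochner and Gasper, and the problem in higher rank

A *Markov operator* on the $L^2$ space of a probability measure is a bounded operator that preserves positivity and fixes the constants. The *Markov sequences* of an orthogonal basis are the eigenvalue sequences of the Markov operators that are diagonal in it. Bochner [Bo] determined them for the ultraspherical polynomials, and Gasper [Ga] for the Jacobi polynomials. Carlen, Geronimo and Loss [CGL] gave short proofs. In each case the answer comes from a product formula with positive measures. We take up the same problem in several variables.

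Let $R$ be a reduced irreducible crystallographic root system spanning a Euclidean space $V$ of dimension $r$. It has $n$ positive roots, simple roots $\alpha_j$, fundamental weights $\varpi_j$, Weyl vector $\rho$, Weyl group $W$ and open dominant chamber $V_+$. Write $\alpha(x)=\langle\alpha,x\rangle$. For $k>0$ put
$$A=\{x:\ 0<\alpha(x)<1\text{ for all }\alpha>0\},\qquad \delta(x)=\prod_{\alpha>0}|2\sin\pi\alpha(x)|^{2k},$$
and let $\mu$ be the probability measure on the alcove $A$ proportional to $\delta\,dx$.

The *Jacobi polynomials* $P_\lambda$ are indexed by dominant weights. They are obtained by orthogonalizing the $W$-orbit sums of the functions $e^{2\pi i\langle\lambda,x\rangle}$ in the dominance order [HS]. We normalize them by $P_\lambda(0)=1$ and put $h_\lambda=\|P_\lambda\|^{-2}$. They form an orthogonal basis of $L^2(\mu)$, satisfy $|P_\lambda|\le1$, and are eigenfunctions of
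$$Lf=\delta^{-1}\operatorname{div}(\delta\nabla f).$$
For $R=A_1$ they are the ultraspherical polynomials. For $R=A_r$ they are the Jack polynomials in $r+1$ variables.

In higher rank, the known positive product formulas rest on geometric models. Compact symmetric spaces give the constant multiplicities $k=\frac12$ and $k=1$, and a few cases with $k=2$ or $4$. Remling and Rösler [RR] interpolated the Grassmannians in their dimension, with one multiplicity fixed at a geometric value. Bakry and Zribi [BZ] adapted the method of [CGL] to $A_2$ and $G_2$. For the flat and noncompact analogues, positivity at all multiplicities is a standing conjecture [R, RV1, RV2, GM]. We know of no published result in rank at least three that covers an interval of constant multiplicities.

**1.1 THEOREM (Product Formula).** *For every $R$ there is $k_0>0$ such that the following holds for $0<k\le k_0$. For all $x,y\in\bar A$ there is a unique probability measure $\mu_{x,y}$ on $\bar A$ with*
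$$P_\lambda(x)P_\lambda(y)=\int_{\bar A}P_\lambda\,d\mu_{x,y}\qquad\text{for all }\lambda.$$

**1.2 THEOREM (Markov Sequences).** *For $0<k\le k_0$, the Markov sequences of $\{P_\lambda\}$ are exactly the sequences $\{\int P_\lambda\,d\sigma\}$ with $\sigma$ a probability measure on $\bar A$, and $\sigma$ is unique. They form a simplex whose extreme points are the sequences $\{P_\lambda(y)\}$, $y\in\bar A$.*

The self-adjoint Markov operators, which are the ones considered in [CGL], correspond to the real sequences.

These theorems do not settle the problem for all $k>0$. The constant $k_0$ depends on $R$, and we do not compute it.

### 1.2 The triple product kernel

For $\mathbf x=(x_1,x_2,x_3)\in A^3$ and $\mathbf v\in W^3$ put
$$\xi_j(\mathbf v)=\langle\varpi_j,\ v_1x_1+v_2x_2+v_3x_3\rangle .$$
Call $\mathbf x$ *generic* if none of these numbers is an integer. With $|\lambda|=\sum_j\langle\lambda,\alpha_j^\vee\rangle$, define the Abel means
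$$K_\varepsilon(\mathbf x)=\sum_\lambda e^{-\varepsilon|\lambda|}h_\lambda P_\lambda(x_1)P_\lambda(x_2)P_\lambda(x_3).$$
They are real, since $\overline{P_\lambda}=P_{-w_0\lambda}$, where $w_0$ is the longest element of $W$. Let $\mathcal C(x)$ be the conjugacy class of $\exp(2\pi ix)$ in the compact simply connected group with root system $R$.

**1.3 THEOREM (The Kernel).** *For $0<k\le k_0$, as $\varepsilon\to0$ the functions $K_\varepsilon$ converge at generic points, and in $L^1_{\rm loc}(A^3)$, to a function $K$. At a generic point, $K>0$ if $1\in\mathcal C(x_1)\mathcal C(x_2)\mathcal C(x_3)$, and $K=0$ otherwise.*

Thus the kernel lives on the polytope of the multiplicative Horn problem, even though no group is attached to these values of $k$.

**Proof of Theorems 1.1 and 1.2, given Theorem 1.3:** Let $f_1,f_2\in C_c^\infty(A)$ be probability densities with respect to $\mu$. The coefficients $\hat f_i(\lambda)=\int f_iP_\lambda\,d\mu$ decay rapidly, as one sees by applying powers of $L$. So
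$$g=\sum_\lambda h_\lambda\hat f_1(\lambda)\hat f_2(\lambda)\overline{P_\lambda}$$
is continuous. Since $\overline{P_\lambda(x)}=P_\lambda(-w_0x)$ and $K\ge0$, we have $g\ge0$. Hence $g$ is a probability density with $\hat g=\hat f_1\hat f_2$.

Let $f_1$ and $f_2$ concentrate at $x$ and $y$. Any weak limit of $g\,d\mu$ serves as $\mu_{x,y}$. Uniqueness holds because the $P_\lambda$ span a dense subspace of $C(\bar A)$.

The operator $f\mapsto\int f\,d\mu_{\cdot,y}$ preserves positivity, the constants and $\mu$. It is therefore a Markov operator on $L^2(\mu)$, with eigenvalues $P_\lambda(y)$. Averaging over $y$ gives every sequence in Theorem 1.2.

Conversely, let $T$ be a diagonal Markov operator. Then $f\mapsto(Tf)(0)$ is a positive unital functional on the span of the $P_\lambda$. It is given by a probability measure $\sigma$, and the eigenvalues of $T$ are $\int P_\lambda\,d\sigma$. ∎

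The rest of the paper proves Theorem 1.3. In Section 2 we collect the solutions of the hypergeometric system into one function $\Theta$ with values in a module over the affine Hecke algebra. In Section 3 we show that the Kazhdan–Lusztig coordinates of $\Theta$ are positive. In Section 4 we write $K$ as the integral of a trilinear form evaluated on $\Theta(x_1),\Theta(x_2),\Theta(x_3)$. In Section 5 we find the signs of the coefficients of this form. Section 6 contains historical remarks.

## 2 The affine Hecke algebra and the hypergeometric system

From now on $0<k<1/(2n)$ and $q^{1/2}=e^{\pi ik}$, except where we say otherwise. The letter $M$ denotes various constants.

### 2.1 The spherical module

Let $P^\vee$ and $Q^\vee$ be the coweight and coroot lattices. Let $\widetilde W=W\ltimes P^\vee$, with length function $\ell$, and let $\widetilde S$ be the set of reflections in the $r+1$ walls of $A$. The Hecke algebra $\mathcal H$ has a basis $T_w$, $w\in\widetilde W$. Its relations are $T_wT_{w'}=T_{ww'}$ when lengths add, and $(T_s-q)(T_s+1)=0$ for $s\in\widetilde S$.

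We recall some standard facts [HKP]. The elements $\theta_d=q^{-\ell(d)/2}T_d$, for antidominant $d\in P^\vee$, generate with their inverses a copy of $\mathbb C[P^\vee]$. The center of $\mathcal H$ is $\mathbb C[P^\vee]^W$. With $e=\sum_{v\in W}T_v$, the module $\mathcal M=\mathcal He$ is free over $\mathbb C[P^\vee]$ on the generator $e$.

For a character $z$ of $P^\vee$, write $z^\alpha=z^{\alpha^\vee}$ and $(gz)^d=z^{g^{-1}d}$. Define a functional on $\mathcal M$ by $\mathrm{ev}_z(\theta_de)=z^d$. Macdonald's formula says that
$$\mathrm{ev}_z(em)=\sum_{g\in W}\kappa(gz)\,\mathrm{ev}_{gz}(m),\qquad \kappa(z)=\prod_{\alpha>0}\frac{q-z^\alpha}{1-z^\alpha}.\tag{2.1}$$

Let $z$ be positive and regular, and let $\mathcal M_z$ be the quotient of $\mathcal M$ on which the center acts through $z$. The $\mathrm{ev}_{gz}$ form a basis of the right module $\mathcal M_z^*$, which is the principal series module of $z$. The $gz$ remain distinct on $Q^\vee$, and $z^\alpha\ne q^{\pm1}$. Hence this module is irreducible, even under the $T_s$ with $s\in\widetilde S$ alone [Ka]. Call a vector *spherical* if $T_v$ acts on it by $q^{\ell(v)}$ for all $v\in W$. The spherical vectors of $\mathcal M_z^*$ are the multiples of (2.1).

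Let $C_w=q^{-\ell(w)/2}\sum_v\mathsf p_{v,w}(q)T_v$ be the Kazhdan–Lusztig basis. We use three facts about it.

**(K1)** If $sw<w$, then $C_sC_w=(q^{1/2}+q^{-1/2})C_w$. Otherwise $C_sC_w$ is a nonnegative integer combination of elements $C_{w'}$ with $sw'<w'$ [KL].

**(K2)** The coefficients of $C_uC_w$ in this basis are Laurent polynomials in $q^{1/2}$ with nonnegative coefficients. They are invariant under $q^{1/2}\mapsto q^{-1/2}$ and have degree at most $\ell(u)$ [KL, Lu].

**(K3)** The $C_w$ with $w$ longest in $wW$ form a basis of $\mathcal M$. There is a set $\mathfrak B$ of $|W|$ such $w$ for which this basis consists of the products $C_b\chi_\eta$. Here $b\in\mathfrak B$, $\eta$ is a dominant coweight, and $\chi_\eta\in\mathbb C[P^\vee]^W$ is the Weyl character [Xi, Bl].

Since $\chi_\eta(z)>0$, the $C_b$ form a basis of $\mathcal M_z$, and each $C_w\in\mathcal M$ becomes a positive multiple of one of them.

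For $I\subsetneq\widetilde S$, with finite parabolic subgroup $W_I$ and longest element $w_I$, put
$$e_I=\sum_{w\in W_I}T_w\Big/\sum_{w\in W_I}q^{\ell(w)},\qquad e_s=e_{\{s\}}.$$
We have $\ell(w_I)\le n$, and $\cos\pi kj>0$ for $|j|\le n$. So $e_I$ is a positive multiple of $C_{w_I}$. By (K2), *$e_I$ acts on $\mathcal M_z$ by a nonnegative matrix with no zero column.*

### 2.2 The hypergeometric system

For $\nu\in V_{\mathbb C}$ put
$$\nu_\alpha=\langle\nu,\alpha^\vee\rangle,\qquad z^d=e^{2\pi i\langle\nu,d\rangle},\qquad c(\nu)=\prod_{\alpha>0}\frac{\Gamma(\nu_\alpha)}{\Gamma(\nu_\alpha+k)}.$$
Let $\mathcal S_\nu$ be the space of solutions on $A$ of the Heckman–Opdam system with spectral parameter $\nu$. The following facts are in [HS, Part I] and [O1, O2].

**(H1)** The space $\mathcal S_\nu$ has dimension $|W|$, and $L$ acts on it by $4\pi^2(k^2|\rho|^2-\langle\nu,\nu\rangle)$. It contains the hypergeometric function $F_\nu$. This function is entire and $W$-invariant in $\nu$, and analytic and $W$-invariant near $x=0$. It satisfies $F_\nu(0)=1$ and $F_{\lambda+k\rho}=P_\lambda$.

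**(H2)** The Harish-Chandra series $\Phi_\nu(x)=e^{2\pi i\langle\nu+k\rho,x\rangle}(1+\cdots)$ is a series in the $e^{2\pi i\alpha_j(x)}$. It converges on $V+iV_+$, and is holomorphic in $\nu$ when $\operatorname{Re}\nu_\alpha>-1$ for all $\alpha>0$. On each real alcove we use its boundary value. For regular imaginary $\nu$, the $\Phi_{g\nu}$ form a basis of $\mathcal S_\nu$, and
$$F_\nu=c(k\rho)^{-1}\sum_{g\in W}c(-g\nu)\Phi_{g\nu}.\tag{2.2}$$

**(H3)** Put $(fT_w)(x)=q^{\ell(w)}f(wx)$. Here $f$ is continued from $A$ to $wA$, passing each separating hyperplane $a=0$ (with $a>0$ on $A$) on the side $\operatorname{Im}a>0$. This makes $\mathcal S_\nu$ a right $\mathcal H$-module.

Near a generic point of the wall $a=0$ of $s$, the function $fe_s$ is analytic and even in $a$. The function $f(1-e_s)$ is $a^{1-2k}$ times such a function. By Hartogs' theorem, $fe_I$ is analytic and $W_I$-invariant near each point of $\bar A$ that lies on exactly the walls in $I$.

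**(H4)** In the variable $X=-2\pi ix$, the following system for $\psi=(\psi_v)_{v\in W}$ is integrable:
$$\partial_\zeta\psi_v=-\langle v\nu,\zeta\rangle\psi_v-\frac k2\sum_{\alpha>0}\alpha(\zeta)\Big[\coth\frac{\alpha(X)}2\,(\psi_v-\psi_{s_\alpha v})-\operatorname{sgn}(v^{-1}\alpha)\,\psi_{s_\alpha v}\Big].$$
For each solution, $\sum_v\psi_v$ lies in $\mathcal S_\nu$. The function $F_\nu$ arises in this way from a solution that is continuous in $k\ge0$. The function $\Phi_\nu$ arises from the series solution with leading term $e^{-\langle\nu+k\rho,X\rangle}\mathbf e_1$, where $\mathbf e_1$ is the coordinate vector of $1\in W$.

**2.1 LEMMA.** *(1) For $x$ in a compact subset of an alcove and $\operatorname{Re}\nu\in\overline{V_+}$, we have $|\Phi_\nu(x)|\le M|e^{2\pi i\langle\nu,x\rangle}|$.*

*(2) Let $\nu$ be regular and imaginary. For $f\in\mathcal S_\nu$, the field $\delta\nabla f$ is bounded on $A$, and $f$ extends continuously to $\bar A$. Each $(F_\nu T_w)(x)$ is jointly continuous in $(k,x)\in[0,1/(2n))\times\bar A$.*

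**Proof:** (1) Fix $\zeta\in V_+$. Along the ray $X+\tau\zeta$, the function $\varphi=e^{\langle\nu+k\rho,X\rangle}\psi$ satisfies $\varphi'=(D+U+B(\tau))\varphi$. Here:

- $D$ is diagonal, with entries $\langle\nu-v\nu,\zeta\rangle$ of nonnegative real part;
- $U$ is independent of $\nu$ and strictly triangular for the Bruhat order, and $(D+U)\mathbf e_1=0$;
- $\|B(\tau)\|\le Me^{-\tau/M}$.

Thus $\|e^{-\tau(D+U)}\|\le M(1+\tau)^n$, uniformly in $\nu$. The series solution satisfies
$$\varphi(\tau)=\mathbf e_1-\int_\tau^\infty e^{(\tau-\tau')(D+U)}B(\tau')\varphi(\tau')\,d\tau',$$
and Gronwall's inequality bounds $\varphi(0)$.

(2) The singular part of the system is $-k\sum_\alpha(1-s_\alpha)\,d\log\sin\pi\alpha(x)$, and $\|1-s_\alpha\|\le2$. Integrating along segments from the center of an alcove gives $|\psi|\le M/\delta$. The singular terms cancel in $\sum_v\partial_\zeta\psi_v$, so $|\nabla f|\le M/\delta$.

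At distance $\tau$ from the boundary along such a segment, $1/\delta\le M\tau^{-2kn}$, which is integrable. For the continuations of $F_\nu$, these estimates are locally uniform in $k\in[0,1/(2n))$. ∎

### 2.3 The function $\Theta$

Let $\nu=it$ with $t\in V$ regular, so that $z$ is positive and regular. If $w$ is an element of $W$ or an antidominant translation, the continuation in (H3) can be made inside $V+iV_+$. It follows that $\Phi_\nu\theta_d=z^d\Phi_\nu$.

By irreducibility and a dimension count, there is an isomorphism $\iota:\mathcal M_z^*\to\mathcal S_\nu$. We normalize it to send the spherical vector (2.1) to $F_\nu$. Comparing eigenvectors of the $\theta_d$ in (2.1) and (2.2) gives $\iota(\mathrm{ev}_{gz})=\phi_{g\nu}$, where
$$\phi_\nu=\frac{c(-\nu)}{c(k\rho)\,\kappa(z)}\,\Phi_\nu=\frac{q^{-n/2}}{c(k\rho)}\prod_{\alpha>0}\frac{\Gamma(1+\nu_\alpha-k)}{\Gamma(1+\nu_\alpha)}\ \Phi_\nu .\tag{2.3}$$
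In particular $F_\nu=\phi_\nu e$, that is,
$$F_\nu(x)=\sum_{v\in W}q^{\ell(v)}\phi_\nu(vx).\tag{2.4}$$
By analytic continuation, (2.4) holds whenever $\operatorname{Re}\nu\in\overline{V_+}$.

**2.2 DEFINITION.** For $x\in\bar A$, let $\Theta(x)\in\mathcal M_z$ be the vector with $l(\Theta(x))=\iota(l)(x)$ for all $l\in\mathcal M_z^*$. Write
$$\Theta(x)=\sum_{b\in\mathfrak B}\Psi_b(x)\,C_b .$$

The function $\Theta$ depends only on the $W$-orbit of $t$, and the $\Psi_b$ form a basis of $\mathcal S_\nu$. For $g,v\in W$,
$$\mathrm{ev}_{gz}(T_v\Theta(x))=q^{\ell(v)}\phi_{g\nu}(vx).\tag{2.5}$$

## 3 A maximum principle in the Kazhdan–Lusztig basis

Fix a regular $t$. The goal of this section is the following.

**3.1 THEOREM.** *$\Psi_b>0$ on $A$ for every $b\in\mathfrak B$.*

We first construct a positive solution of the adjoint boundary value problem. The anti-involution $T_w^\flat=T_{w^{-1}}$ sends $\chi_\eta$ to $\chi_{-w_0\eta}$. So the formula
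$$\omega(m)=F_{-\nu}\,m^\flat$$
defines a linear map $\omega:\mathcal M_z\to\mathcal S_{-\nu}$. It is nonzero on $e$, and hence injective by irreducibility. Put $\omega_b=\omega(C_b)$.

**3.2 LEMMA.** *$\omega_b>0$ on $\bar A$ for every $b$.*

**Proof:** The function $F_{-\nu}$ is real on $A$. By (H3), $\overline{fT_s}=\bar fT_s^{-1}$, so complex conjugation corresponds to the Kazhdan–Lusztig involution. This involution fixes $C_b^\flat$, so $\omega_b$ is real.

At $k=0$, $\omega_b$ is a positive combination of real exponentials. Suppose the lemma fails. By Lemma 2.1 there is then a first $k>0$ at which all the $\omega_b$ are nonnegative and $\omega_b(x_0)=0$ for some $b$ and some $x_0\in\bar A$.

Let $I$ be the set of walls through $x_0$, which may be empty. By (H3) and continuity, $(fT_s)(x_0)=qf(x_0)$ for every solution $f$ and every $s\in I$. Hence
$$f:=\omega_be_I=\omega(e_IC_b)$$
vanishes at $x_0$. It is a nontrivial nonnegative combination of the linearly independent functions $\omega_{b'}$. So $f\ge0$ on $A$, and $f\not\equiv0$.

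Near $x_0$, $f$ is analytic and $W_I$-invariant. Its lowest Taylor term is therefore a nonzero, nonnegative homogeneous polynomial of positive degree. This polynomial is killed by the leading part $\delta_I^{-1}\operatorname{div}\delta_I\nabla$ of $L$, where $\delta_I$ is the product of $|a|^{2k}$ over the hyperplanes $a=0$ through $x_0$. By Green's formula, its integral against $\delta_I$ over a sphere centered at $x_0$ vanishes. This is a contradiction. ∎

**Proof of Theorem 3.1:** Both $\Psi_b$ and $\omega_b$ solve $Lf=\Lambda f$, with $\Lambda=4\pi^2(|t|^2+k^2|\rho|^2)$. Fix a complex number $\epsilon$, put $u_b=\operatorname{Re}(\epsilon\Psi_b)$, and let $\mathbf 1_b$ be the indicator function of $\{u_b>0\}$. Consider the vector field
$$\mathbf j=\delta\sum_b\mathbf 1_b\,(\omega_b\nabla u_b-u_b\nabla\omega_b).$$
It is bounded, by Lemma 2.1. By Kato's inequality and Lemma 3.2,
$$\operatorname{div}\mathbf j=\delta\sum_b\omega_b\,(L-\Lambda)u_b^+$$
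is a nonnegative measure.

We compute the flux near a generic point of the wall $a=0$ of $s$. Call $b$ *reflecting* if $sb<b$, and *absorbing* otherwise. By (K1) and (K3), $e_s$ fixes $C_b$ for reflecting $b$, while for absorbing $b'$,
$$e_sC_{b'}=\sum_{b\ \rm reflecting}J_{bb'}C_b,\qquad J_{bb'}\ge0 .$$

By (H3), $e_s\Theta$ is analytic, and $(1-e_s)\Theta$ is $a^{1-2k}$ times an analytic function. So $u_b$ is the sum of an analytic function and $a^{1-2k}\gamma_b$, with $\gamma_b$ analytic. The first summand vanishes for absorbing $b$. For reflecting $b$, the function $\omega_b$ is analytic, and $e_s(1-e_s)=0$ gives
$$\gamma_b=-\sum_{b'\ \rm absorbing}J_{bb'}\gamma_{b'}.$$
For absorbing $b'$, we have $\omega_{b'}=\sum_bJ_{bb'}\omega_b$ on the wall.

Let $\partial$ be the inward normal derivative, and put $\varkappa=\lim_{a\to0}\delta\,\partial(a^{1-2k})>0$. For either kind of index, $\delta(\omega_b\partial u_b-u_b\partial\omega_b)\to\varkappa\,\omega_b\gamma_b$ as $a\to0$. Therefore the inward normal component of $\mathbf j$ is
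$$\varkappa\sum_{b\ \rm reflecting}\ \sum_{b'\ \rm absorbing}\omega_b\,J_{bb'}\,\gamma_{b'}\,(\mathbf 1_{b'}-\mathbf 1_b)+o(1),\tag{3.1}$$
locally uniformly on the open face. Since $\mathbf 1_{b'}=1$ exactly where $\gamma_{b'}>0$, every term of this sum is nonnegative.

Apply the divergence theorem on simplices with faces parallel to those of $A$, and let them increase to $A$. Neighborhoods of the faces of codimension two contribute arbitrarily little, because $\mathbf j$ is bounded. The total divergence is minus the inward flux, and both are nonnegative in the limit. So both vanish.

Since $\operatorname{div}\mathbf j=0$, each $u_b^+$ solves $Lf=\Lambda f$ and is analytic on $A$. Hence no $u_b$ changes sign.

Let $\mathfrak B_+$ be the set of $b$ with $u_b\ge0$ and $u_b\not\equiv0$. Suppose that $b'\in\mathfrak B_+$ is absorbing for $s$. Then $\gamma_{b'}$ does not vanish identically on the wall, since the only exponents of $L$ there are $0$ and $1-2k$. The vanishing of the flux (3.1) forces $b\in\mathfrak B_+$ whenever $J_{bb'}>0$. So the span of $\{C_b:b\in\mathfrak B_+\}$ is stable under every $e_s$. By irreducibility, $\mathfrak B_+$ is empty or equals $\mathfrak B$.

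Thus, for each $\epsilon$, the numbers $\operatorname{Re}(\epsilon\Psi_b(x))$ are all $\ge0$ or all $\le0$. It follows that all the values $\Psi_b(x)$ lie on a single ray in $\mathbb C$.

To identify the ray, note that $m\mapsto\omega(m)(0)$ and $m\mapsto\mathrm{ev}_z(em)$ are spherical functionals that agree at $m=e$. They are therefore equal, and
$$1=F_\nu(0)=\sum_b\omega_b(0)\Psi_b(0).$$
Hence $\Psi_b\ge0$. Since $\Psi_b\not\equiv0$, the strong maximum principle gives $\Psi_b>0$ on $A$. ∎

## 4 The kernel as an integral

Fix a generic $\mathbf x$. For $\mathbf m=(m_1,m_2,m_3)\in\mathcal M^3$ put
$$Z_z(\mathbf m)=\sum_{\mathbf v\in W^3}\ \prod_{i=1}^3\mathrm{ev}_z(T_{v_i}m_i)\ \prod_{j=1}^r\frac{y_j^{-\lfloor\xi_j(\mathbf v)\rfloor}}{1-y_j},\qquad y_j=q^{-1}z^{\alpha_j},$$
$$\Pi_z(\mathbf m)=\sum_{g\in W}\kappa(gz)\,Z_{gz}(\mathbf m).\tag{4.1}$$
This is a trilinear form on $\mathcal M_z$. It depends on $\mathbf x$ only through the integers $\lfloor\xi_j(\mathbf v)\rfloor$, so only finitely many forms occur.

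**4.1 PROPOSITION.** *The functions $K_\varepsilon$ converge at generic points, and in $L^1_{\rm loc}(A^3)$, to*
$$K(\mathbf x)=c_k\,i^rq^{-n/2}\int_{V_+}\Pi_z\big(\Theta(x_1),\Theta(x_2),\Theta(x_3)\big)\,\frac{dt}{|c(it)|^2},\tag{4.2}$$
*where $c_k>0$ and $z^d=e^{-2\pi\langle t,d\rangle}$.*

**Proof:** Opdam's norm and evaluation formulas [HS] give $h_\lambda=h(\lambda+k\rho)$, where for some $c_k>0$,
$$h(\nu)=c_k\prod_{\alpha>0}\frac{\nu_\alpha\,\Gamma(\nu_\alpha+k)}{\Gamma(\nu_\alpha+1-k)}=c_k\,\frac{q^{-n/2}\kappa(z)}{c(\nu)c(-\nu)} .\tag{4.3}$$
The second equality is the reflection formula for $\Gamma$.

Use the coordinates $\nu_j=\langle\nu,\alpha_j^\vee\rangle$. By (2.4), $K_\varepsilon$ is the sum, over $\mathbf v\in W^3$ and $\nu_j\in k+\mathbb Z_{\ge0}$, of
$$f_{\mathbf v}(\nu)=e^{-\varepsilon\sum_j(\nu_j-k)}\,h(\nu)\prod_iq^{\ell(v_i)}\phi_\nu(v_ix_i).$$
This function is holomorphic for $\operatorname{Re}\nu_j\ge0$. By (2.3), Lemma 2.1 and Stirling's formula,
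$$|f_{\mathbf v}(\nu)|\le M\prod_j(1+|\nu_j|)^{-k}\,e^{-\varepsilon\operatorname{Re}\nu_j-2\pi\xi_j(\mathbf v)\operatorname{Im}\nu_j},$$
locally uniformly in $\mathbf x\in A^3$.

Let $f$ be a function of one variable that obeys such a bound, with $\xi\notin\mathbb Z$. Put $y=e^{2\pi i(\nu-k)}$. The function $f\,y^{-\lfloor\xi\rfloor}/(y-1)$ decays exponentially in the right half plane away from its poles. The residue theorem gives
$$\sum_{l\ge0}f(k+l)=i\int_{\mathbb R}f(it)\,\frac{y^{-\lfloor\xi\rfloor}}{1-y}\,dt .$$

Apply this in each variable. The resulting integrand is at most $M\prod_j|t_j|^{-k}e^{-2\pi\|\xi_j\||t_j|}$, where $\|\cdot\|$ is the distance to $\mathbb Z$. Its integral is at most $M\prod_j\|\xi_j\|^{k-1}$. This is locally integrable in $\mathbf x$, because the $\xi_j(\mathbf v)$ are affine coordinates for $x_3$. So we may let $\varepsilon\to0$, in both senses.

By (2.5), the limit is
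$$i^r\int_Vh(it)\,Z_z\big(\Theta(x_1),\Theta(x_2),\Theta(x_3)\big)\,dt.$$
Insert (4.3) and fold $V$ onto $V_+$ to obtain (4.2). ∎

## 5 Parabolic bundles and the sign of the integrand

The form (4.1) is a rational function of $q^{1/2}$ and $z$. We study it by taking $q$ to be a power of a large prime $p$, and return to $q=e^{2\pi ik}$ at the end.

### 5.1 The trilinear form as a count

Let $G$ be the split adjoint group with root system $R$, and $B$ a Borel subgroup. Fix three rational points of $\mathbb P^1$. Every $G$-bundle on $\mathbb P^1$ is isomorphic to $\mathcal O(\eta)$ for a unique dominant coweight $\eta$, its *type*. By a *parabolic bundle* $\mathcal P$ we mean a $G$-bundle with type in $Q^\vee$, together with a flag at each of the three points.

A reduction $\sigma$ of $\mathcal P$ to $B$ has a degree $d\in Q^\vee$, normalized so that a positive root $\alpha$ gives a line bundle of degree $\alpha(d)$. It also has relative positions $v_i\in W$ to the three flags, with $v_i=1$ when the flags agree. Put
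$$N(\sigma)=\{j:\ \langle\varpi_j,d\rangle+\xi_j(\mathbf v)>0\}.$$
Call $\mathcal P$ *stable* if $N(\sigma)=\emptyset$ for all reductions over the algebraic closure. As $\mathbf x$ is generic, semistability and stability coincide.

Over $\mathbb C$, the stable parabolic bundles form a proper Deligne–Mumford stack $\mathcal N$. It is nonempty exactly when $1\in\mathcal C(x_1)\mathcal C(x_2)\mathcal C(x_3)$ [TW]. By spreading out, both statements persist for all large $p$.

An element of $\mathcal M$ is a function of the relative position of an affine flag and a lattice. So a triple $\mathbf m\in\mathcal M^3$ turns a function $\varphi$ on $G$-bundles into a function $\mathbf m\varphi$ on parabolic bundles, by summing over modifications at the three points. The triple $(e,e,e)$ just forgets the flags.

For $z$ with $z^\alpha>q$ for all $\alpha>0$, define the normalized Eisenstein series on $G$-bundles by
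$$E_z=\kappa(z)\sum_{\sigma_0}q^{\langle\rho,d(\sigma_0)\rangle}z^{d(\sigma_0)} ,$$
where $\sigma_0$ runs over the reductions to $B$.

We need its constant term [Ha]. Fix $d$, $\mathbf v$ and $g\in W$. Count the pairs $(\mathcal P,\sigma)$ with invariants $(d,\mathbf v)$, with weights $1/|\mathrm{Aut}|$. By Riemann–Roch their total weight is
$$(q-1)^{-r}\,q^{-n-2\langle\rho,d\rangle+\sum_i\ell(v_i)}.\tag{5.1}$$
In $\mathbf mE_z$, keep only the reductions $\sigma_0$ whose position relative to $\sigma$ at the generic point is $g$. The average of this partial sum over all such pairs is
$$\kappa(gz)\,q^{\langle\rho,d\rangle}(gz)^d\prod_iq^{-\ell(v_i)}\,\mathrm{ev}_{gz}(T_{v_i}m_i).\tag{5.2}$$

For $\mathbf m=(e,e,e)$ this is the Gindikin–Karpelevich formula for $\mathbb P^1$. Each $\alpha>0$ with $g\alpha<0$ contributes the factor $(q-z^{-\alpha})/(1-qz^{-\alpha})$, and the product of these factors is $\kappa(gz)/\kappa(z)$.

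The general case follows because modifications commute with the averaging and do not change generic positions. To identify the local factors, start from a flag that agrees with $\sigma$. All $q^{\ell(v)}$ modifications of type $v\in W$ have position $v$. All modifications by an antidominant translation $d'$ keep the flag on $\sigma$ and add $d'$ to its degree.

A $B$-bundle of dominant degree splits, so the formula without flags gives
$$E_z(\mathcal O(\eta))=q^{\langle\rho,\eta\rangle}\sum_{g\in W}\kappa(gz)(gz)^\eta=:E_z(\eta).\tag{5.3}$$
This is a multiple of a Hall–Littlewood polynomial. It is a Laurent polynomial in $q^{1/2}$ and $z$, and its exponents lie in the convex hull of $W\eta$. At $q=1$ it equals $\Sigma_\eta(z):=\sum_gz^{g\eta}$.

**5.1 LEMMA.** *For all $\mathbf m\in\mathcal M^3$,*
$$\Pi_z(\mathbf m)=q^n(1-q)^r\sum_{\mathcal P\in\mathcal N(\mathbb F_q)}\frac{(\mathbf mE_z)(\mathcal P)}{|\mathrm{Aut}\,\mathcal P|}.\tag{5.4}$$

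**Proof:** The reductions of $\mathcal P$ to $B$ are the chambers of the Tits building of $G$ over $\mathbb F_q(\mathbb P^1)$. The number $\langle\varpi_j,d\rangle+\xi_j(\mathbf v)$ depends only on the vertex of type $j$ of the chamber. Extend these numbers linearly over each chamber, to get a function on the cone over the building.

This function is concave on every apartment [Be, HeS]. Across a wall, concavity says that the parabolic degrees of two distinct line subbundles of a rank two bundle add up to at most that of the bundle. So the set where the function is positive is convex, and is contractible if it is not empty.

That set retracts onto the subcomplex $\mathcal D$ spanned by the vertices with positive value. The complex $\mathcal D$ is finite, since a bundle has only finitely many reductions of each maximal parabolic type with degree above a given bound. The canonical reduction is defined over $\mathbb F_q$, so $\mathcal D$ is empty exactly when $\mathcal P$ is stable. Hence $1-\chi(\mathcal D)$ is the indicator function of stability.

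Fix a chamber $\sigma_0$. If its position relative to $\sigma$ is $g$, put $D(g)=\{j:g^{-1}\alpha_j<0\}$. Each simplex lies in a unique chamber closest to $\sigma_0$. The simplices for which this chamber is $\sigma$ are the faces of $\sigma$ whose set of types contains $D(g)$. Therefore
$$1-\chi(\mathcal D)=\sum_\sigma\ \sum_{D(g)\subset I\subset N(\sigma)}(-1)^{|I|}=\sum_{\sigma:\ N(\sigma)=D(g)}(-1)^{|D(g)|}.$$

Insert this in the sum in (5.4), once for each term $\sigma_0$ of the Eisenstein series, and sum first over $\mathcal P$ and $\sigma_0$. Write $d=\sum_jd_j\alpha_j^\vee$ and $y_j=q^{-1}(gz)^{\alpha_j}$. By (5.1) and (5.2), the sum becomes
$$\frac{q^{-n}}{(q-1)^r}\sum_g\kappa(gz)\sum_{\mathbf v}\prod_i\mathrm{ev}_{gz}(T_{v_i}m_i)\prod_{j\in D(g)}\Big(-\sum_{d_j+\xi_j>0}y_j^{d_j}\Big)\prod_{j\notin D(g)}\Big(\sum_{d_j+\xi_j<0}y_j^{d_j}\Big).$$
We have $y_j<1$ for $j\in D(g)$, and $y_j>1$ otherwise. So every series converges, and each bracket equals $-y_j^{-\lfloor\xi_j\rfloor}/(1-y_j)$. For $m_i=T_{w_i}e$ all terms are nonnegative apart from the displayed signs, which justifies the rearrangement. ∎

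### 5.2 Positivity

Fix $\mathbf b\in\mathfrak B^3$ and put $C_{\mathbf b}=(C_{b_1},C_{b_2},C_{b_3})$. Let $\mathcal N_{\mathbf b}$ classify the stable parabolic bundles together with modifications to a $G$-bundle, in positions at most $b_i$.

Over $\mathcal N$, the stack $\mathcal N_{\mathbf b}$ is a bundle of products of Schubert varieties. So it is a proper Deligne–Mumford stack. Let $\pi:\mathcal N_{\mathbf b}\to\mathrm{Bun}_G$ record the modified bundle. Locally over $\mathrm{Bun}_G$, the stack $\mathcal N_{\mathbf b}$ is open in the product of $\mathrm{Bun}_G$ with three affine Schubert varieties.

We normalize intersection complexes to be the constant sheaf in degree zero on the smooth locus. The trace function of $\mathrm{IC}_{\mathcal N_{\mathbf b}}$ is then a product of three Kazhdan–Lusztig polynomials [KL]. Let $a_\eta(q)$ be the weighted sum of this function over the points whose image under $\pi$ has type $\eta$. Let $\mathcal T$ be the finite set of types in the image of $\pi$. Then (5.4) reads
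$$\Pi_z(C_{\mathbf b})=q^{n-\sum_i\ell(b_i)/2}(1-q)^r\sum_{\eta\in\mathcal T}a_\eta(q)E_z(\eta).\tag{5.5}$$

We use the following elementary fact, which follows from the linear independence of the functions $l\mapsto\gamma^l$. Suppose that a finite sum $\sum\pm\gamma^l$ agrees with a rational function of $q=p^l$ for all large $l$. Then the $\gamma$ that do not cancel are integral powers of $p$. The function is thus a Laurent polynomial, and its value at $q=1$ is the sum of the signs.

In terms of $q$ and the variables $q^{\langle\rho,d\rangle}z^d$, both $q^{\sum\ell(b_i)/2}\Pi_z(C_{\mathbf b})$ and $E_z(\eta)$ are rational functions that do not depend on the field. The $E_z(\eta)$ are linearly independent functions of $z$. So $a_\eta$ is a rational function of $q$. By the trace formula and the fact above, it is a Laurent polynomial. Consequently (5.5) is an identity of rational functions, and it holds at $q=e^{2\pi ik}$.

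**5.2 LEMMA.** *There is $c_0>0$ such that, for all positive $z$ and all $\eta_0\in\mathcal T$,*
$$\sum_{\eta\in\mathcal T}a_\eta(1)\,\Sigma_\eta(z)\ \ge\ c_0\,\Sigma_{\eta_0}(z).$$

**Proof:** Let $\overline{\mathrm{Bun}}{}_B^{\,d}$ be Drinfeld's compactification of the stack of $B$-bundles of degree $d$. (For adjoint $G$, see [Sc].) It is proper over $\mathrm{Bun}_G$. Let $\mathcal F_d$ be the direct image of its intersection complex, and let $f_d(\eta)$ be the trace of Frobenius on the stalk of $\mathcal F_d$ at $\mathcal O(\eta)$.

By [BG, §2.2] and [BFGM], compactification multiplies the Eisenstein series by $\prod_{\alpha>0}\zeta(q^{-1}z^{-\alpha})$, where $\zeta(y)=1/((1-y)(1-qy))$. In our normalization this says that
$$\sum_df_d(\eta)\,q^{\langle\rho,d\rangle}z^d=E_z(\eta)\prod_{\alpha>0}\frac1{(1-qz^{-\alpha})(1-q^{-1}z^{-\alpha})}.\tag{5.6}$$
In particular, $f_d(\eta)$ is a Laurent polynomial in $q$.

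Consider the cohomology
$$H_d=H^*\big(\mathcal N_{\mathbf b},\ \mathrm{IC}_{\mathcal N_{\mathbf b}}\otimes\pi^*\mathcal F_d\big).$$
The complex is locally an external product of pure complexes of weight zero, and $\mathcal N_{\mathbf b}$ is proper. So $H_d^j$ is pure of weight $j$ [BBD]. The alternating trace of Frobenius on $H_d$ is the Laurent polynomial $\sum_\eta a_\eta(q)f_d(\eta)$. By purity, eigenvalues in different degrees cannot cancel, so the odd cohomology vanishes. Thus
$$\dim H_d=\sum_\eta a_\eta(1)\,f_d(\eta)\big|_{q=1}.\tag{5.7}$$

Now work on a finite type open substack of $\mathrm{Bun}_G$ that contains the image of $\pi$. It has finitely many geometric points, with connected automorphism groups. By the decomposition theorem [BBD, Su], $\mathcal F_d$ is geometrically a direct sum of shifts of the intersection complexes of the closures of these points.

Let $N_d$ be the number of summands whose support contains $\mathcal O(\eta_0)$. Since $f_d(\eta_0)|_{q=1}$ is the Euler characteristic of the stalk, it is at most $MN_d$, with $M$ independent of $d$.

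By the local product structure of $\pi$, each of these summands contributes to $H_d$ the intersection cohomology of the preimage of its support. This preimage is nonempty, because $\eta_0\in\mathcal T$, so the contribution is not zero. Therefore
$$\dim H_d\ \ge\ N_d\ \ge\ M^{-1}f_d(\eta_0)\big|_{q=1}.$$

Take $z$ with $z^\alpha>1$ for all $\alpha>0$. Multiply this inequality by $z^d$ and sum over $d$, using (5.6) at $q=1$ and (5.7). Cancelling the positive factor $\prod_{\alpha>0}(1-z^{-\alpha})^{-2}$ gives the lemma for such $z$. The general case follows by $W$-invariance and continuity. ∎

**Proof of Theorem 1.3:** Return to $q=e^{2\pi ik}$. Then $i(1-q)=2q^{1/2}\sin\pi k$, and (5.5) becomes
$$i^rq^{-n/2}\,\Pi_z(C_{\mathbf b})=(2\sin\pi k)^r\,\mathcal G_{\mathbf b}(q,z),\qquad \mathcal G_{\mathbf b}=q^{(n+r-\sum_i\ell(b_i))/2}\sum_{\eta\in\mathcal T}a_\eta(q)E_z(\eta).$$
If $\mathcal N$ is empty, then $\mathcal G_{\mathbf b}=0$. Otherwise $\mathcal T$ is nonempty.

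For positive $z$, every monomial of $E_z(\eta)$ is at most $\Sigma_\eta(z)$. Hence
$$|\mathcal G_{\mathbf b}(q,z)-\mathcal G_{\mathbf b}(1,z)|\le Mk\max_{\eta\in\mathcal T}\Sigma_\eta(z).$$
By Lemma 5.2, $\operatorname{Re}\mathcal G_{\mathbf b}(q,z)>0$ for all positive $z$ as soon as $k<c_0/M$. There are finitely many triples $\mathbf b$ and finitely many forms $\Pi$. So a single $k_0\in(0,1/(2n))$ works for all of them.

Since $K$ is real and the $\Psi_b$ are real, Proposition 4.1 gives
$$K(\mathbf x)=c_k(2\sin\pi k)^r\sum_{\mathbf b\in\mathfrak B^3}\int_{V_+}\operatorname{Re}\mathcal G_{\mathbf b}(q,z)\ \Psi_{b_1}(x_1)\Psi_{b_2}(x_2)\Psi_{b_3}(x_3)\,\frac{dt}{|c(it)|^2}.$$
By Theorem 3.1, this is positive when $\mathcal N$ is nonempty. It is zero when $\mathcal N$ is empty. ∎

## 6 Historical Remarks

Gasper [Ga] proved his theorem by evaluating the triple sum. The proof in [CGL] instead starts from an operator with a geometric meaning at special parameters, and then lets a dimension vary continuously. The higher rank results of [RR] also vary a dimension. Our argument goes back to the triple sum. Geometry still supplies the sign, but the quantity that is varied is the size $q$ of a finite field, which is continued to $e^{2\pi ik}$.

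Several steps adapt known ideas.

- The appearance of the affine Hecke algebra at $q=e^{2\pi ik}$ is due to Heckman and Opdam.
- Lemma 5.1 is a parabolic, function field version of the formula for the period of a truncated Eisenstein series [JLR]. Its integer parts are of the kind found in the solution of the Harder–Narasimhan recursion [LR].
- The contractibility of the destabilizing complex goes back to Mumford. Orlik [Or] used it in a similar way for period domains.
- Section 3 is a Perron–Frobenius argument. Its conclusion resembles the positivity of pure partition functions in the theory of multiple SLE [KP].

Equal multiplicities are needed for the positivity statements (K1) and (K2), and for the use of a split group. Theorem 3.1 holds on the explicit range $k<1/(2n)$. The further restriction $k\le k_0$ enters only in the last step of Section 5. Large multiplicities remain beyond this method.
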